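\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\e}{\mathbb{E}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{A quantitative Parisi formula for the ground state energy\\ in the mixed $p$-spin model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a polynomial rate of convergence in the Parisi formula for every mixed $p$-spin model, uniformly down to zero temperature. Odd interactions and an external field are allowed. The error in the mean is always $O(\sqrt{\log N/N})$. It is $O(N^{-\lambda})$ with $\lambda>1/2$ when the mixture is even or the field vanishes. For even mixtures with a field, this gives a central limit theorem for the ground state energy centered at the Parisi value. Without a field, we obtain polynomial superconcentration for all mixtures.
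\end{abstract}

\section{Introduction and main results}

Let $\xi(t)=\sum_{k\geq2}c_k^2t^k$ be a nonzero series with $\sum_k2^kc_k^2<\infty$, and let $p$ be the smallest index with $c_p\neq0$. Fix $h\in\mathbb R$. We study the Hamiltonian
$$
H_N(\sigma)=X_N(\sigma)+h\sum_{i=1}^N\sigma_i,\qquad \sigma\in\Sigma_N=\{-1,+1\}^N,
$$
where $X_N$ is centered Gaussian with $\e X_N(\sigma)X_N(\sigma')=N\xi(\sigma\cdot\sigma'/N)$. The Sherrington-Kirkpatrick (SK) model is the case $\xi(t)=t^2/2$. The free energy and the ground state energy are
$$
F_N(\beta)=\frac1{\beta N}\log\sum_{\sigma\in\Sigma_N}e^{\beta H_N(\sigma)},\qquad
L_N=F_N(\infty)=\max_{\sigma\in\Sigma_N}\frac{H_N(\sigma)}N.
$$

Their limits are described as follows. Let $0\leq m\leq1/2$. For $1\leq\beta<\infty$, let $\cU_{\beta,m}$ consist of the nondecreasing right continuous functions $\gamma:[0,1]\to[m,\beta]$ with $\gamma(1)=\beta$. Let $\cU_{\infty,m}$ consist of the nondecreasing, right continuous and integrable functions $\gamma:[0,1)\to[m,\infty)$. Denote by $\Psi_{\gamma,\beta}$ the solution of the Parisi PDE
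$$
\partial_t\Psi=-\frac{\xi''(t)}2\bigl(\partial_x^2\Psi+\gamma(t)(\partial_x\Psi)^2\bigr),\qquad
\Psi(1,x)=\frac{\log(2\cosh\beta x)}\beta,
$$
where the boundary condition is $|x|$ if $\beta=\infty$. It is defined by the Cole-Hopf transformation for step functions and by $L^1$-continuity in general. Set
$$
\cP_\beta(\gamma,h)=\Psi_{\gamma,\beta}(0,h)-\frac12\int_0^1t\xi''(t)\gamma(t)dt,\qquad
P_\beta(m)=\inf_{\gamma\in\cU_{\beta,m}}\cP_\beta(\gamma,h),
$$
and write $P_\beta=P_\beta(0)$. For finite $\beta$, the convergence $F_N(\beta)\to P_\beta$ is the Parisi formula, due to Guerra \cite{G} and Talagrand \cite{T06} for even $\xi$ and to Panchenko \cite{P14} in general. Auffinger and Chen \cite[Theorem 1]{AC17} proved that $L_N\to P_\infty$ almost surely.

Our purpose is to make this convergence quantitative. Define
$$
\kappa=\begin{cases}1/3,&\text{if $c_2\neq0$ or $h\neq0$},\\ 1/(12p^3),&\text{otherwise},\end{cases}
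\qquad\qquad \lambda=\frac{1+\kappa}{2+\kappa}.
$$
Thus $\lambda>1/2$ always, and $\lambda=4/7$ unless $c_2=h=0$. Throughout the paper, $C$ is a constant that depends only on $\xi$ and $h$ and may change from line to line.

\begin{theorem}[Quantitative Parisi formula]\label{thm1}
For all $N\geq2$ and $\beta\in[1,\infty]$,
$$
-CN^{-\lambda}\leq \e F_N(\beta)-P_\beta\leq
\begin{cases}
0,&\text{if $\xi$ is convex on $[-1,1]$},\\
CN^{-\lambda},&\text{if $h=0$},\\
C\sqrt{\log N/N},&\text{in all cases}.
\end{cases}
$$
In particular, these bounds hold for $\e L_N-P_\infty$.
\end{theorem}

The first upper bound is Guerra's and covers all even mixtures. By Gaussian concentration, Theorem \ref{thm1} contains the theorem of Auffinger and Chen. Since $N^{-\lambda}$ is below the scale $N^{-1/2}$ of Gaussian fluctuations, we can also identify the next term in the formula.

\begin{theorem}[Fluctuations]\label{thm2}
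Let $\beta\in[1,\infty]$. The limit $v_\beta=2\lim_{m\downarrow0}(P_\beta(m)-P_\beta)/m$ exists, and it is positive if and only if $h\neq0$.
\begin{itemize}
\item[$(i)$] If $h\neq0$ and $\xi$ is convex on $[-1,1]$, then $\sqrt N(F_N(\beta)-P_\beta)$ converges in law to a centered Gaussian variable of variance $v_\beta$.
\item[$(ii)$] For every $\xi$ and $h$, we have $\Var(NF_N(\beta))\leq v_\beta N+CN^{1-\lambda/2}$. In particular, if $h=0$, then $\Var(\max H_N)\leq CN^{3/4}$ for every mixture, and $\Var(\max H_N)\leq CN^{5/7}$ if also $c_2\neq0$.
\end{itemize}
\end{theorem}

The closest earlier work is that of Aronow and Lopatto \cite{AL} on the SK model with $h=0$. They proved the rate $N^{-1/2}$ uniformly in temperature. Using Lopatto's theorem \cite{L} that the Parisi measure of this model is supported on an interval, they improved it to $N^{-2/3}$ at low and zero temperature, and bounded the variance by $CN^{7/15}$. For that model their bounds are stronger than ours, and the variance at fixed low temperature is determined in \cite{OAI}. Boursier and Mourrat \cite{BM} adapted the method of \cite{AL} to non-convex multi-species models with external fields, where they obtain explicit bounds on overlap fluctuations and identify the limiting free energy. We know of no earlier bound of order $o(N^{-1/2})$ on $|\e L_N-P_\infty|$ outside the zero-field SK model. Our proof needs no assumption on the Parisi measure.

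For even mixtures with $h\neq0$, central limit theorems centered at the mean $\e F_N(\beta)$ were proved by Chen, Dey and Panchenko \cite{CDP} at positive temperature and by Chen, Handschy and Lerman \cite{CHL} at zero temperature. The new point in $(i)$ is the centering. For even mixtures with $h=0$, it was shown in \cite{CHL} that $\Var(\max H_N)=o(N)$.

We approach both theorems through
$$
f_N(m)=\frac1{mN}\log\e e^{mNF_N(\beta)},\qquad f_N(0)=\e F_N(\beta),
$$
whose limit for fixed $m$ was studied in \cite{T07,CGKLM}. The scheme by which we compare $f_N(m)$ with $P_\beta(m)$ is due to Aronow and Lopatto. One minimizes Guerra's interpolation over $\gamma$ at every time, reads a Hessian bound from the optimality conditions, and applies the Brascamp-Lieb inequality conditionally on the spin, over windows of quantiles of $d\gamma$. Lemmas \ref{lem:opt}--\ref{lem:V} are our versions of these steps.

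Three further difficulties arise. First, the field destroys the gauge symmetry used in \cite{AL}. We work on sets of fixed magnetization and remove the constraint by convex duality; compare \cite{JS} for constrained ground states in the limit. Second, the Hessian bound degenerates near the origin when $c_2=0$. This is handled by a separate tail estimate, Lemma \ref{lem:deg}. Third, the comparison is more accurate than $N^{-1/2}$ only when $m\gg N^{-1/2}$. We therefore use it at $m\asymp N^{-\lambda/2}$, show that $P_\beta(m)$ is affine up to $O(m^2)$, and extrapolate to $m=0$ with the convexity of $f_N$, a property found by Chen \cite{C}.

\begin{remark}
We do not claim that $\lambda$ is optimal. When $h\neq0$ and $\xi$ is not convex, our upper bound is too weak to give $(i)$, and we leave that case open. Any fixed $\beta<1$ is covered by rescaling $\xi$ and $h$.
\end{remark}

\section{Interpolation for the Parisi PDE}\label{sec2}

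In this section and the next, $\beta\in[1,\infty)$ and $m\in(0,1/2]$. We write $\gamma\in\cU_{\beta,m}$ as $\gamma(t)=m+\nu([0,t])$, where $\nu$ is a measure on $[0,1]$ of mass $\beta-m$. It is the image of Lebesgue measure on $(m,\beta)$ under
$$
Q(u)=\inf\{t:\gamma(t)\geq u\}.
$$
Note that $Q(u)\in\supp\nu$ and $\gamma(Q(u))\geq u$. We realize the disorder as $X_N(\sigma)=g\cdot\chi(\sigma)$, with $g$ a finite-dimensional standard Gaussian vector and $\chi(\sigma)\cdot\chi(\sigma')=N\xi(\sigma\cdot\sigma'/N)$.

Fix a nonempty $S\subseteq\Sigma_N$ and $s\in[0,1]$, and put $\tau=1-s$. For each $g$, let $\Phi$ solve
\begin{equation}\label{pde}
\partial_t\Phi=-\frac{\tau\xi''}2\bigl(\Delta\Phi+\gamma|\nabla\Phi|^2\bigr),\qquad
\Phi(1,y)=\frac1\beta\log\sum_{\sigma\in S}e^{\beta(\sqrt sX_N(\sigma)+y\cdot\sigma+h\sum_i\sigma_i)}
\end{equation}
on $[0,1]\times\mathbb R^N$. Define
$$
\varphi_S(s,\gamma)=\frac1{mN}\log\e e^{m\Phi(0,0)}-\frac\tau2\int_0^1t\xi''\gamma\,dt,\qquad
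\psi_S(s)=\min_{\gamma\in\cU_{\beta,m}}\varphi_S(s,\gamma).
$$
For $S=\Sigma_N$, we have $\varphi_S(0,\gamma)=\cP_\beta(\gamma,h)$ and $\varphi_S(1,\gamma)=f_N(m)$.

We attach to \eqref{pde} a law $\mathbf P$, with expectation $\E$, for a triple $(g,Y,\sigma)$. The vector $g$ has density proportional to $e^{m\Phi(0,0)}$ with respect to the Gaussian law. With $W$ an independent Brownian motion in $\mathbb R^N$,
$$
dY_t=\tau\xi''(t)\gamma(t)\nabla\Phi(t,Y_t)dt+(\tau\xi''(t))^{1/2}dW_t,\qquad Y_0=0.
$$
Finally, $\sigma\in S$ is drawn from the Gibbs weights in $\Phi(1,Y_1)$. A subscript $t$ on $\E$, $\Var$ or $\Cov$ indicates conditioning on $g$ and $(Y_w)_{w\leq t}$. Set
$$
M_t=\E_t\sigma,\qquad \Gamma_t=\Cov_t(\sigma),\qquad K_t=\nabla^2\Phi(t,Y_t),
$$
$$
r_t=\frac{|M_t|^2}N,\qquad \bar r(t)=\E r_t,\qquad \rho_t=\frac{(\Tr\Gamma_t^2)^{1/2}}N.
$$
Let $R_t=\sigma\cdot\sigma'/N$, where $(Y,\sigma)$ and $(Y',\sigma')$ share $g$ and the path up to time $t$, and are conditionally independent afterwards. Then $\E_tR_t=r_t$.

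Suppose first that $\nu$ has finite support. If $\gamma=\gamma_0$ on $[t,t')$, the Cole-Hopf transformation gives
\begin{equation}\label{CH}
\Phi(t,y)=\frac1{\gamma_0}\log\e\exp\gamma_0\Phi\bigl(t',y+\sqrt{\tau(\xi'(t')-\xi'(t))}\,g'\bigr),
\end{equation}
where the expectation is over a standard Gaussian $g'\in\mathbb R^N$. By Girsanov's theorem, the law of $Y$ on this interval has density $\exp\gamma_0(\Phi(t',Y_{t'})-\Phi(t,Y_t))$ with respect to the driftless law. Let $D$ be the gradient in $(g,y)$ and $\zeta=(\sqrt s\chi(\sigma),\sigma)$. Differentiating \eqref{CH} and using backward induction, we obtain
\begin{equation}\label{hess}
D\Phi(t,Y_t)=\E_t\zeta,\qquad
D^2\Phi(t,Y_t)=\gamma(t)\Cov_t(\zeta)+\int_{(t,1]}\E_t\Cov_w(\zeta)\,\nu(dw).
\end{equation}
The same formulas hold for the diffusion started from any $(t,y)$. Hence $\Phi$ is jointly convex in $(g,y)$, and $K_t\succeq\gamma(t)\Gamma_t$.

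For fixed $N$ and $\beta$, \eqref{hess} bounds $D\Phi$ and $D^2\Phi$ uniformly in $\nu$. The derivatives of each higher order solve a linear parabolic system whose coefficients and source are controlled by lower orders. They are therefore bounded uniformly as well, by the maximum principle and Gronwall's inequality. The maximum principle also shows that $\gamma\mapsto\Phi$ is Lipschitz from $L^1$ to the supremum norm. Consequently $\Phi$, its derivatives in $(g,y)$ and the law $\mathbf P$ extend continuously to the $L^1$-compact set $\cU_{\beta,m}$, and the minimum defining $\psi_S$ is attained. For the same reason, it suffices to prove the identities below and Lemma \ref{lem:BL} for finitely supported $\nu$; formulas for derivatives pass to the limit in integrated form.

It\^o's formula gives $dM_t=(\tau\xi'')^{1/2}K_tdW_t$ and
\begin{equation}\label{ito}
d\Phi(t,Y_t)=\tfrac12\tau N\xi''\gamma\,r_t\,dt+(\tau\xi'')^{1/2}M_t\cdot dW_t.
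\end{equation}
Thus $r_t$ is a submartingale, $\bar r$ is continuously differentiable, and $\bar r'(t)=\tau\xi''(t)\E\Tr K_t^2/N$. Since $K_t\succeq\gamma(t)\Gamma_t\succeq0$, whenever $\tau\xi''(t)>0$ we have
\begin{equation}\label{trace}
\gamma(t)^2\,\E\rho_t^2\leq\frac{\gamma(t)}{N^2}\E\Tr(K_t\Gamma_t)\leq\frac{\bar r'(t)}{\tau N\xi''(t)}.
\end{equation}

The first identity of the next lemma is Guerra's interpolation formula \cite{G,T07}.

\begin{lemma}\label{lem:der}
Let $G(t)=\int_t^1\xi''(w)(\bar r(w)-w)dw$. For $0<s<1$,
\begin{equation}\label{ds}
\partial_s\varphi_S(s,\gamma)=-\frac12\int\E\bigl[\xi(R_t)-\xi(t)-\xi'(t)(R_t-t)\bigr]\nu(dt).
\end{equation}
For $0\leq s\leq1$ and $\tilde\gamma\in\cU_{\beta,m}$ with measure $\tilde\nu$, the derivative of $\varphi_S(s,\cdot)$ at $\gamma$ in the direction $\tilde\gamma-\gamma$ is
\begin{equation}\label{dg}
\frac\tau2\int_0^1(\tilde\gamma-\gamma)(t)\,\xi''(t)(\bar r(t)-t)dt=\frac\tau2\int G\,d(\tilde\nu-\nu).
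\end{equation}
\end{lemma}

\begin{proof}
The linearization of \eqref{pde} is the backward equation of $Y$. Varying $\gamma$ produces the source $\tau\xi''(\tilde\gamma-\gamma)|\nabla\Phi|^2/2$, which gives \eqref{dg}.

For \eqref{ds}, the parameter $s$ enters in three places. By Gaussian integration by parts in $g$ and \eqref{hess}, the factor $\sqrt s$ contributes
$$
\frac12\Bigl(\beta\xi(1)-\int\E\xi(R_t)\,\nu(dt)\Bigr).
$$
By linearization and \eqref{hess}, the factor $\tau$ in \eqref{pde} contributes
$$
-\frac1{2N}\int_0^1\xi''\,\E\bigl(\Tr K_t+\gamma|M_t|^2\bigr)dt
=-\frac12\Bigl(\beta\xi'(1)-\int\xi'(t)\E R_t\,\nu(dt)\Bigr).
$$
The linear term contributes $\frac12(\beta\theta(1)-\int\theta\,d\nu)$, where $\theta(t)=t\xi'(t)-\xi(t)$. These add up to \eqref{ds}.
\end{proof}

\begin{lemma}[Optimality]\label{lem:opt}
Let $s<1$ and let $\gamma$ minimize $\varphi_S(s,\cdot)$. Every $q\in\supp\nu$ minimizes $G$ on $[0,1]$ and satisfies $\bar r(q)=q$ and $\bar r'(q)\leq1$.
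\end{lemma}

\begin{proof}
The first claim follows from \eqref{dg} by taking for $\tilde\nu$ a point mass at a minimizer of $G$. If $0<q<1$, the other two claims are $G'(q)=0$ and $G''(q)\geq0$. If $q=0$, then $\int_0^t\xi''(w)(\bar r(w)-w)dw\leq0$ for all $t$, which forces $\bar r(0)=0$ and $\bar r'(0)\leq1$. If $q=1$, then $G\geq0$ forces $\bar r(1)=1$. In that case $K_1=\beta\Gamma_1=0$, so $\bar r'(1)=0$.
\end{proof}

At $s=0$ the vector $g$ plays no role, and \eqref{dg} and Lemma \ref{lem:opt} remain valid for $m=0$. With $N=1$ and $S=\Sigma_1$, they apply to $\cP_\beta(\cdot,h)$ itself.

A \emph{shell} is a nonempty set $S_a=\{\sigma\in\Sigma_N:\sum_i\sigma_i=Na\}$. Following \cite{AL}, we consider the observable
$$
Z_t=1-\frac{|\sigma-M_t|^2}N=\frac{2\sigma\cdot M_t-|M_t|^2}N,
$$
which satisfies $\E_tZ_t=r_t$.

\begin{lemma}\label{lem:BL}
Let $S$ be a shell and $s<1$. For every interval $I\subseteq(m,\beta)$, under $\mathbf P$,
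\begin{equation}\label{BL1}
\Var\Bigl(\int_IZ_{Q(u)}du\Bigr)\leq\frac4{N^2}\int_I\E\Tr\bigl(K_{Q(u)}\Gamma_{Q(u)}\bigr)du.
\end{equation}
Moreover, for every $t\in[0,1]$,
\begin{equation}\label{BL2}
\E\bigl|\Phi(t,Y_t)-\E\Phi(t,Y_t)\bigr|^p\leq CN^{p/2}\bigl(\E R_t^2+t\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Approximating $Q$ uniformly by step functions, we may assume that $\nu$ has finite support. Partition $[0,1]$ at its atoms and at $t$. Let $\mathbf g$ consist of $g$ and the increments of $Y$ along this partition, normalized to be standard Gaussian under the driftless law. At each partition point, $(g,Y_w)=J_w\mathbf g$ for a linear map $J_w$. Multiplying the densities described above, we see that the conditional law of $\mathbf g$ given $\sigma$ has Lebesgue density $e^{-\Lambda}$, where
$$
\Lambda(\mathbf g)=\frac{|\mathbf g|^2}2+\int\Phi(w,Y_w)\,\nu(dw)+\text{an affine function of }\mathbf g.
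$$
The Brascamp-Lieb inequality \cite{BL} states that, for a probability density $e^{-\Lambda}$ with $\nabla^2\Lambda\succ0$, the variance of a smooth function $F$ is at most the mean of $\nabla F\cdot(\nabla^2\Lambda)^{-1}\nabla F$.

The law of $(X_N,Y,\sigma)$ is invariant under permutations of the sites, and these act transitively on $S$. Both random variables in the statement are invariant under this action. Their conditional means given $\sigma$ are therefore constant, and it suffices to bound their conditional fluctuations.

Let $F=\int_IZ_{Q(u)}du$. The derivative of $Z_w$ in a direction $\mathbf e$ is $2N^{-1}D^2\Phi[(0,\sigma-M_w),J_w\mathbf e]$. As $D^2\Phi\succeq0$, the Cauchy-Schwarz inequality yields
$$
(\mathbf e\cdot\nabla F)^2\leq\bigl(\mathbf e\cdot\nabla^2\Lambda\,\mathbf e\bigr)\,
\frac4{N^2}\int_I(\sigma-M_{Q(u)})\cdot K_{Q(u)}(\sigma-M_{Q(u)})\,du.
$$
Choosing $\mathbf e=(\nabla^2\Lambda)^{-1}\nabla F$ and taking expectations proves \eqref{BL1}.

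Since $\nabla^2\Lambda\succeq\mathrm{Id}$, the conditional law satisfies the Poincar\'e inequality with constant $1$. It thus satisfies the standard consequence $\|F-\E F\|_p\leq C_p\|\nabla F\|_p$. For $F=\Phi(t,Y_t)$, \eqref{hess} gives
$$
|\nabla F|^2=sN\E_t\xi(R_t)+\tau\xi'(t)|M_t|^2\leq CN(\E_tR_t^2+t).
$$
The last bracket is at most $2$ and $p\geq2$, so \eqref{BL2} follows.
\end{proof}

\section{Control of the overlap}\label{sec3}

The goal of this section is to show that $\psi_S$ is nearly constant on every shell.

\begin{proposition}\label{prop:shell}
If $S=S_a$ and $N^{-1/2}\leq m\leq1/2$, then
$$
|\psi_S(1)-\psi_S(0)|\leq\frac C{\sqrt N}\min\Bigl\{\frac{(m\sqrt N)^{-1/3}}{\xi''(a^2)},\ (m\sqrt N)^{-1/(12p^3)}\Bigr\}.
$$
\end{proposition}

Fix such $S$ and $m$, a time $s\in(0,1)$, and a minimizer $\gamma$ of $\varphi_S(s,\cdot)$. For $u\in(m,\beta)$ and $q=Q(u)$, put
$$
V(u)=\xi''(q)\,\E(R_q-q)^2,\qquad T(u)=\E\bigl|\xi(R_q)-\xi(q)-\xi'(q)(R_q-q)\bigr|.
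$$
We will use repeatedly that $C^{-1}t^{p-2}\leq\xi''(t)\leq Ct^{p-2}$ on $[0,1]$. We first bound the overlap at time $q$ by averages of $Z_t$ on the two sides of $q$.

\begin{lemma}\label{lem:sand}
Let $A^\pm=\int Z_t\,\mu^\pm(dt)$, where $\mu^-$ and $\mu^+$ are probability measures on $[0,q]$ and $[q,1]$, respectively. Then
$$
\E(R_q-q)^2\leq C\bigl(\E(A^+-q)^2+\E(A^--q)^2+\E\rho_q^2\bigr).
$$
The same holds with $A^-=0$.
\end{lemma}

\begin{proof}
For $t\geq q$ we have $\E_qZ_t=\E_qr_t\geq r_q$. For $t\leq q$ we have $\E_qZ_t=r_q-|M_q-M_t|^2/N$. Let $\bar M=\int M_t\,\mu^-(dt)$, or $\bar M=0$ if $A^-=0$. In both cases,
$$
\E_qA^-\leq r_q\leq\E_qA^+,\qquad d:=\frac{|M_q-\bar M|^2}N\leq\E_q(A^+-A^-).
$$
Also $A^--\E_qA^-=2(\sigma-M_q)\cdot\bar M/N$. Therefore
$$
\frac{M_q\cdot\Gamma_qM_q}{N^2}\leq\frac{2\bar M\cdot\Gamma_q\bar M}{N^2}+2\rho_qd\leq\frac12\Var_q(A^-)+\rho_q^2+d^2.
$$
Insert these bounds into the identity
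$$
\E_q(R_q-q)^2=(r_q-q)^2+\frac{2M_q\cdot\Gamma_qM_q}{N^2}+\rho_q^2
$$
and apply Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:V}
For $U\geq m$ and $J=[U,2U]\cap(m,\beta)$,
$$
\int_JV(u)du\leq CU(\tau NU^2)^{-2/3}.
$$
\end{lemma}

\begin{proof}
Extend $Q$ by $-1$ on $(-\infty,m]$ and by $2$ on $[\beta,\infty)$, and set $\Delta_\delta(u)=Q(u+\delta)-Q(u-\delta)$. Then $\int_{\mathbb R}\Delta_\delta(u)du=6\delta$. We claim that, for a constant $C_0$ depending only on $\xi$,
\begin{equation}\label{window}
V(u)\leq C_0\Bigl(\frac1{\tau Nu\delta}+\Delta_\delta(u)^2\Bigr),\qquad 0<\delta\leq u/2.
\end{equation}
Let $q=Q(u)$. The claim is trivial if $\xi''(q)=0$. It is also trivial if $[u-\delta,u+\delta]\not\subset(m,\beta)$, since then $\Delta_\delta(u)\geq1$. Otherwise, let $A^+$ be the average of $Z_{Q(\cdot)}$ over $[u,u+\delta]$. Let $A^-$ be its average over $[u-\delta,u]$ if $Q(u-\delta)\geq q/2$, and let $A^-=0$ if not. Lemma \ref{lem:opt} gives $|\E A^\pm-q|\leq2\Delta_\delta(u)$ in every case. On each window that is used, $\xi''(Q(\cdot))\geq\xi''(q)/C$ and $\gamma(Q(\cdot))\geq u/2$. Thus \eqref{trace}, \eqref{BL1} and Lemma \ref{lem:opt} give
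$$
\xi''(q)\Var(A^\pm)\leq\frac C{\tau Nu\delta},\qquad \xi''(q)\E\rho_q^2\leq\frac1{\tau Nu^2},
$$
and \eqref{window} follows from Lemma \ref{lem:sand}.

Let $x_0=(\tau NU^2)^{-1/3}$. As $V$ is bounded, we may assume $x_0\leq1$. For $x\geq x_0$, take $\delta=Ux_0^3/(2x^2)\leq U/2$. By \eqref{window}, $V\leq C_0(2x^2+\Delta_\delta^2)$ on $J$. Markov's inequality then gives
$$
\bigl|\{u\in J:V(u)>3C_0x^2\}\bigr|\leq\frac{6\delta}x=\frac{3Ux_0^3}{x^3}.
$$
Hence $\int_JV\leq CUx_0^2+CUx_0^3\int_{x_0}^\infty x^{-2}dx\leq CUx_0^2$.
\end{proof}

If $c_2=0$, the weight $\xi''(q)$ vanishes at the origin, and $V$ no longer controls $T$. The next lemma uses the fact that $q$ is a global minimizer of $G$ to show that the overlap rarely exceeds a multiple of $q$ by much.

\begin{lemma}\label{lem:deg}
Suppose $p\geq3$. There is a function $\Theta\geq0$, depending only on $p$, such that, with $z=u\sqrt N\geq1$,
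$$
T(u)\leq Cz^{1/6}V(u)+C\Theta(\tau,z),\qquad \int_0^1\Theta(\tau,z)d\tau\leq Cz^{-1-1/(12p^3)}.
$$
\end{lemma}

\begin{proof}
Let $q=Q(u)$. We first show that if $q\leq y\leq1/16$ and $\tau z^2y^p\geq1$, then
\begin{equation}\label{Ty}
T(u)\leq C\Bigl(V(u)+y^p1_{\{y>q\}}+y\min\{1,(\tau zy^{p-1})^{-p}\}+\frac y{\sqrt\tau z}+\frac{y^{2-p}}{\tau z^2}\Bigr).
\end{equation}

\emph{Step 1: bounds at later times.} Since $G(q)\leq G(16y)$,
$$
\bar r(8y)\bigl(\xi'(16y)-\xi'(8y)\bigr)\leq\int_q^{16y}\xi''\bar r\,dw\leq\int_q^{16y}w\xi''\,dw\leq16y\,\xi'(16y).
$$
As $\xi'(8y)\leq\xi'(16y)/2$, we get $\bar r(8y)\leq32y$. Hence there are $t_1\in[y,2y]$ and $t_2\in[4y,8y]$ with $\bar r'(t_i)\leq32$. By \eqref{trace},
\begin{equation}\label{rho}
\E\rho_{t_i}^2\leq CB^2,\qquad\text{where } B^2:=\frac{y^{2-p}}{\tau z^2}\leq y^2.
\end{equation}
Let $w\leq4y$, and condition the two copies defining $R_w$ on their paths up to time $t_2$. The conditional mean of $R_w^2$ is $N^{-2}\Tr(\Pi\Pi')$, where $\Pi=\Gamma_{t_2}+M_{t_2}M_{t_2}^T$ and primes refer to the second copy. These matrices are positive semidefinite, with $\Tr\Pi'=N$ and $\|\Pi\|_{\rm op}\leq N(r_{t_2}+\rho_{t_2})$. It follows that $\E R_w^2\leq Cy$.

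\emph{Step 2: the upper tail of $r_{t_1}$.} Let $\hat r$ be the average of $r_t$ over $[2y,4y]$ with weight $\xi''\gamma$. The total weight is at least $uy^{p-1}/C$. Integrate \eqref{ito} over this interval. By \eqref{BL2} and Step 1, the two boundary terms have centered $p$-th moments at most $CN^{p/2}y$. So does the stochastic integral, whose quadratic variation is at most $CNy$. Therefore
$$
\E|\hat r-\E\hat r|^p\leq Cy(\tau zy^{p-1})^{-p}.
$$
We have $r_{t_1}\leq\E_{t_1}\hat r$ and $\E\hat r\leq32y$. Also $r_{t_1}\leq1$ and $\E r_{t_1}\leq32y$. Together these give
$$
A:=\E(r_{t_1}-32y)_+^p\leq Cy\min\{1,(\tau zy^{p-1})^{-p}\}.
$$

\emph{Step 3: the tail of $R_q$.} Condition the two copies defining $R_q$ on their paths up to time $t_1$, and drop the subscript $t_1$. Write
$$
R_q=\frac{M\cdot M'}N+\frac{(\sigma-M)\cdot M'}N+\frac{M\cdot(\sigma'-M')}N+\frac{(\sigma-M)\cdot(\sigma'-M')}N.
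$$
The first term is at most $(r+r')/2$ in absolute value. The second is bounded by $2\sqrt{r'}$ and has conditional second moment at most $\rho r'$, so its conditional $p$-th absolute moment is at most $C\rho(r')^{p/2}$. The third is symmetric to the second. The fourth is bounded by $4$ and has conditional second moment at most $\rho\rho'$. By \eqref{rho} and the Cauchy-Schwarz inequality,
$$
\E(|R_q|-32y)_+^p\leq C\bigl(A+B(y^p+A)^{1/2}+B^2\bigr)\leq C\bigl(A+By^{p/2}+B^2\bigr).
$$
By Taylor's formula, the integrand of $T(u)$ is at most $C\max(|R_q|,q)^{p-2}(R_q-q)^2$. On $\{|R_q|>64y\}$, this is at most $C(|R_q|-32y)_+^p$. The complementary event contributes at most $CV(u)$ if $y=q$, and at most $Cy^p$ in any case. This proves \eqref{Ty}.

\emph{Step 4: the choice of $y$.} For $z$ below a constant depending on $p$, take $\Theta=1$. We may thus assume that $z$ is so large that the choices of $y$ below are at most $1/16$. Put $b=z^{-1/(6p)}$ and $\varepsilon=1/(p^2-1)$. If $q>b$, then $T\leq Cb^{2-p}V\leq Cz^{1/6}V$. For $q\leq b$ we distinguish three ranges of $\tau$.

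If $\tau\leq z^{-3/2}$, we use $T\leq C$ and set $\Theta=1$.

If $z^{-3/2}<\tau\leq(z\sqrt b)^{-1}$, we take $y=b$. Then $\tau z^2y^p\geq1$, and \eqref{Ty} gives $T\leq C(V+b)$. We set $\Theta=b$.

If $\tau>(z\sqrt b)^{-1}$, let $\omega=(\tau z)^{-1}<\sqrt b$ and $y_0=\omega^{p\varepsilon}$, and take $y=\max(q,y_0)$. This is allowed because $y_0^p=\omega^{1+\varepsilon}\geq\omega^2\geq(\tau z^2)^{-1}$. Moreover,
$$
y(\tau zy^{p-1})^{-p}\leq\omega^py_0^{1+p-p^2}=\omega^{1+\varepsilon},\qquad
\frac{y_0}{\sqrt\tau z}\leq y_0\omega\leq\omega^{1+\varepsilon},\qquad
\frac{y^{2-p}}{\tau z^2}\leq y_0^{2-p}\omega^2\leq\omega^{1+\varepsilon}.
$$
So \eqref{Ty} gives $T\leq C(V+\Theta)$ with $\Theta=(\tau z)^{-1-\varepsilon}+b/(\sqrt\tau z)$.

Adding the three ranges,
$$
\int_0^1\Theta\,d\tau\leq z^{-3/2}+\frac{\sqrt b}z+\frac{b^{\varepsilon/2}}{\varepsilon z}+\frac{2b}z\leq Cz^{-1-1/(12p^3)}.\qedhere
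$$
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:shell}]
By \eqref{ds}, the functions $\varphi_S(\cdot,\gamma)$ are Lipschitz uniformly in $\gamma$, so $\psi_S$ is Lipschitz. Suppose that $\psi_S$ is differentiable at $s\in(0,1)$, and let $\gamma$ be a minimizer at $s$. The nonnegative function $\varphi_S(\cdot,\gamma)-\psi_S$ vanishes at $s$, whence
$$
|\psi_S'(s)|=|\partial_s\varphi_S(s,\gamma)|\leq\frac12\int_m^\beta T(u)du.
$$
The coordinates of $M_t$ add up to $Na$, so $r_t\geq a^2$. By Lemma \ref{lem:opt}, $Q(u)\geq a^2$, and thus $\xi''(a^2)T\leq CV$. Summing Lemma \ref{lem:V} over $U=2^jm$, $j\geq0$, gives
$$
\int_m^\beta V\,du\leq C\tau^{-2/3}N^{-1/2}(m\sqrt N)^{-1/3}.
$$
Integration in $s$ proves the first bound. If $p=2$, it implies the second. If $p\geq3$, the same summation and Lemma \ref{lem:deg} give
$$
|\psi_S'(s)|\leq C\tau^{-2/3}N^{-1/2}(m\sqrt N)^{-1/6}+C\int_m^\infty\Theta(\tau,u\sqrt N)du,
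$$
and the second bound follows on integrating in $s$.
\end{proof}

\section{Proof of the quantitative Parisi formula}\label{sec4}

We need the following representation from \cite[Corollaries 1 and 2]{AC17}, valid for $\beta\leq\infty$. With $B_t=\int_0^t\xi''(w)^{1/2}dW_w$ for a scalar Brownian motion $W$,
\begin{equation}\label{control}
\Psi_{\gamma,\beta}(0,x)=\sup_{|\alpha|\leq1}\e\Bigl[\Psi_{\gamma,\beta}\Bigl(1,x+\int_0^1\xi''\gamma\alpha\,dt+B_1\Bigr)-\frac12\int_0^1\xi''\gamma\alpha^2dt\Bigr],
\end{equation}
where $\alpha$ is progressively measurable. It shows that $\cP_\beta(\gamma,x)$ is jointly convex in $(\gamma,x)$ and $1$-Lipschitz in $x$. It also shows that
$$
0\leq\cP_\beta(\gamma,h)-\cP_\infty(\gamma,h)\leq\frac{\log2}\beta\qquad\text{for }\gamma\in\cU_{\beta,m}.
$$
Since bounded functions are $L^1$-dense in $\cU_{\infty,m}$, we obtain
\begin{equation}\label{zero}
\lim_{\beta\to\infty}P_\beta(m)=P_\infty(m).
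\end{equation}
Both $P_\beta(m)$ and $f_N(m)$ are bounded uniformly in $\beta\geq1$ and $0\leq m\leq1/2$, and $\Var(NF_N(\beta))\leq\xi(1)N$ by the Poincar\'e inequality. We may therefore assume from now on that $N$ is large.

\begin{lemma}\label{lem:mag}
For $1\leq\beta<\infty$, $\gamma\in\cU_{\beta,0}$ and $x>0$,
$$
\partial_x\Psi_{\gamma,\beta}(0,x)\geq\ell(x):=\e\tanh(x+B_1)>0.
$$
\end{lemma}

\begin{proof}
We may assume that $\gamma$ is a step function. The function $\phi=\partial_x\Psi_{\gamma,\beta}$ is odd and nondecreasing in $x$, so
$$
\partial_t\phi+\tfrac12\xi''\partial_x^2\phi=-\xi''\gamma\phi\,\partial_x\phi\leq0\qquad\text{for }x\geq0.
$$
Thus $\phi(t,x+B_t)$, stopped when $x+B_t$ hits $0$, is a supermartingale. Let $E$ be the event that $0$ is not hit by time $1$. Then $\phi(0,x)\geq\e1_E\tanh\beta(x+B_1)\geq\e1_E\tanh(x+B_1)$. The last quantity is positive, and equals $\ell(x)$ by the reflection principle.
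\end{proof}

\begin{proposition}[Exponential moments]\label{prop:mom}
For $\beta\in[1,\infty]$ and $N^{-1/2}\leq m\leq1/2$,
$$
|f_N(m)-P_\beta(m)|\leq\frac C{\sqrt N}(m\sqrt N)^{-\kappa}+\frac{C\log N}{mN}.
$$
\end{proposition}

\begin{proof}
By \eqref{zero}, we may assume $\beta<\infty$. There are $N+1$ shells and $x\mapsto x^{m/\beta}$ is subadditive, so
\begin{equation}\label{end1}
0\leq f_N(m)-\max_a\psi_{S_a}(1)\leq\frac{\log(N+1)}{mN}.
\end{equation}
We claim that, at the other end of the interpolation,
\begin{equation}\label{end0}
0\leq P_\beta(m)-\max_a\psi_{S_a}(0)\leq\frac{C\log N}{mN}.
\end{equation}
The first inequality holds because $\Phi$ is increasing in $S$.

For the second, note that $x\mapsto\inf_{\gamma\in\cU_{\beta,m}}\cP_\beta(\gamma,x)$ is convex and $1$-Lipschitz. Let $a_*\in[-1,1]$ be a subgradient at $h$. Choose a shell $S=S_a$ with $|a-a_*|\leq2/N$ and $|a|\leq1-2/N$. Let $\gamma\in\cU_{\beta,m}$ be a step function. Since $\ell(x)\geq1-2e^{2\xi'(1)-2x}$, Lemma \ref{lem:mag} and symmetry provide $x$ with
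$$
\partial_x\Psi_{\gamma,\beta}(0,x)=a,\qquad |x|\leq C\log N.
$$
Take $s=0$ and replace $h$ by $x$ in \eqref{pde}. Let $\Phi^S$ and $\Phi$ be the solutions for $S$ and $\Sigma_N$, and let $\mathbf P$ be the law attached to $\Phi$. Then
\begin{equation}\label{restrict}
(\Phi^S-\Phi)(t,Y_t)\geq\frac1m\log\E_t1_{\{\sigma\in S\}}.
\end{equation}
Indeed, at $t=1$ there is equality with $\beta$ in place of $m$, and the logarithm is nonpositive. If $\gamma=\gamma_0\geq m$ on $[t,t')$, then by \eqref{CH} and Jensen's inequality,
$$
(\Phi^S-\Phi)(t,Y_t)=\frac1{\gamma_0}\log\E_te^{\gamma_0(\Phi^S-\Phi)(t',Y_{t'})}\geq\frac1m\log\E_te^{m(\Phi^S-\Phi)(t',Y_{t'})},
$$
and \eqref{restrict} follows by backward induction. Under $\mathbf P$, the spins are independent with mean $a$. Hence $S$ is a most likely shell, and $\mathbf P(\sigma\in S)\geq1/(N+1)$. Restoring the field $h$, whose contribution is constant on $S$, we find
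\begin{align*}
\varphi_S(0,\gamma)&\geq\cP_\beta(\gamma,x)+(h-x)a-\frac{\log(N+1)}{mN}\\
&\geq P_\beta(m)+(a_*-a)(x-h)-\frac{\log(N+1)}{mN}\geq P_\beta(m)-\frac{C\log N}{mN}.
\end{align*}
The shell does not depend on $\gamma$ and step functions are dense, so \eqref{end0} holds.

If $c_2\neq0$ or $h=0$, the result now follows from \eqref{end1}, \eqref{end0} and Proposition \ref{prop:shell}. Suppose that $h\neq0$, and put $\eta=\frac12\int_0^{|h|}\ell(x)dx>0$. If $|ha|\leq\eta$, Lemma \ref{lem:mag} gives
$$
\varphi_{S_a}(0,\gamma)\leq\cP_\beta(\gamma,0)+ha\leq\cP_\beta(\gamma,h)-\eta,
$$
so $\psi_{S_a}(0)\leq P_\beta(m)-\eta$. By \eqref{end0} and the second bound in Proposition \ref{prop:shell}, for large $N$ such a shell attains neither the maximum in \eqref{end1} nor that in \eqref{end0}. All other shells satisfy $\xi''(a^2)\geq1/C$, and the first bound in Proposition \ref{prop:shell} gives the result with $\kappa=1/3$.
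\end{proof}

It remains to understand the constrained infimum for small $m$.

\begin{lemma}\label{lem:exp}
For every $\beta\in[1,\infty]$ there is $v_\beta\in[0,C]$ such that
\begin{equation}\label{exp}
0\leq P_\beta(m)-P_\beta-\frac{v_\beta m}2\leq Cm^2,\qquad 0\leq m\leq\frac12.
\end{equation}
If $h=0$, then $v_\beta=0$. If $h\neq0$, then $v_\beta\geq\xi(\ell(|h|)^2)>0$.
\end{lemma}

\begin{proof}
Assume first that $\beta<\infty$. Let $\gamma$ minimize $\cP_\beta(\cdot,h)$ on $\cU_{\beta,0}$. We use the notation of Section \ref{sec2} with $N=1$, $S=\Sigma_1$ and $s=0$, writing $\gamma(t)=\nu([0,t])$. Set
$$
v_\beta=G(0)-\min G\in[0,\xi'(1)].
$$
By Lemma \ref{lem:opt}, $G=\min G$ on $\supp\nu$. Any $\tilde\gamma\in\cU_{\beta,m}$ is the distribution function of a measure $\tilde\nu\geq m\delta_0$ of mass $\beta$. Hence $\int G\,d(\tilde\nu-\nu)\geq mv_\beta$, and the lower bound in \eqref{exp} follows from \eqref{dg} and convexity.

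For the upper bound, take $\tilde\gamma=\max(\gamma,m)$. Then $\tilde\nu-m\delta_0\leq\nu$, so $\int G\,d(\tilde\nu-\nu)=mv_\beta$. Let $\tilde r$ be the function $\bar r$ associated with $\tilde\gamma$, and let $q_m=\inf\{t:\gamma(t)\geq m\}$. Convexity and \eqref{dg} at $\tilde\gamma$ give
\begin{align*}
\cP_\beta(\tilde\gamma,h)-\cP_\beta(\gamma,h)&\leq\frac12\int_0^{q_m}(\tilde\gamma-\gamma)\,\xi''\,(\tilde r(t)-t)dt\\
&\leq\frac{v_\beta m}2+Cm\sup_{[0,q_m]}|\tilde r-\bar r|.
\end{align*}
The two PDE solutions agree at time $q_m$. Before that time, both diffusions have drift at most $m\xi''$ in absolute value. By Girsanov's theorem and Pinsker's inequality, their laws up to time $q_m$, from any common starting point, are within $Cm$ of the driftless law in total variation. The spatial derivative of each solution is bounded by $1$ and is a martingale along its own diffusion. So the two derivatives differ by at most $Cm$ on $[0,q_m]\times\mathbb R$. Using the total variation bound once more, $|\tilde r-\bar r|\leq Cm$ on $[0,q_m]$. This proves \eqref{exp}.

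If $h\neq0$, Lemma \ref{lem:mag} gives $\bar r\geq\bar r(0)\geq t_0:=\ell(|h|)^2$. Therefore
$$
v_\beta\geq G(0)-G(t_0)\geq\int_0^{t_0}\xi''(t)(t_0-t)dt=\xi(t_0).
$$
Now let $h=0$ and $q=\min\supp\nu$. If $q=0$, then $v_\beta=0$. Otherwise $Y$ has no drift on $[0,q]$, and $M_q$ is an odd function of the Gaussian variable $Y_q$. Its Hermite expansion has no constant term, so for $t\leq q$,
$$
\bar r(t)\leq\frac{\xi'(t)}{\xi'(q)}\bar r(q)\leq\frac tq\bar r(q)=t.
$$
Thus $v_\beta=G(0)-G(q)\leq0$, and again $v_\beta=0$.

Finally, let $\beta\to\infty$ along a sequence for which $v_\beta$ converges, and call the limit $v_\infty$. By \eqref{zero}, all the claims pass to the limit.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
The function $f_N$ is convex on $[0,\infty)$, by \cite{C}. To recall why, write $NF_N(\beta)=F(g)$ with $F$ convex and Lipschitz. The stochastic control formula for Gaussian exponential moments reads
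$$
Nf_N(m)=\sup_\alpha\e\Bigl[F\Bigl(W_1+m\int_0^1\alpha\,dt\Bigr)-\frac m2\int_0^1|\alpha|^2dt\Bigr],
$$
with $\alpha$ bounded and progressively measurable. This is a supremum of convex functions of $m$.

Set $m_N=N^{-\lambda/2}$ and
$$
d_N(m)=f_N(m)-P_\beta-\frac{v_\beta m}2.
$$
Our choice of $\lambda$ gives $N^{-1/2}(m_N\sqrt N)^{-\kappa}=m_N^2=N^{-\lambda}$. Since $\lambda<2/3$, also $\log N/(m_NN)\leq CN^{-\lambda}$. Proposition \ref{prop:mom} and Lemma \ref{lem:exp} yield
\begin{equation}\label{two}
|d_N(m_N)|+|d_N(2m_N)|\leq CN^{-\lambda}.
\end{equation}
The convex function $d_N$ lies above the extension of its chord over $[m_N,2m_N]$. Hence
\begin{equation}\label{low}
d_N(m)\geq-2|d_N(m_N)|-|d_N(2m_N)|\geq-CN^{-\lambda},\qquad 0\leq m\leq m_N.
\end{equation}
At $m=0$, this is the lower bound of the theorem.

For the upper bounds, note that $\e F_N(\beta)\leq f_N(m)$ by Jensen's inequality. If $h=0$, then $v_\beta=0$ and we use \eqref{two}. In general, we take $m=\sqrt{\log N/N}$ in Proposition \ref{prop:mom} and Lemma \ref{lem:exp}. If $\xi$ is convex on $[-1,1]$, then \eqref{ds} with $S=\Sigma_N$ is nonpositive, so
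\begin{equation}\label{guerra}
f_N(m)\leq P_\beta(m),\qquad 0<m\leq1/2.
\end{equation}
This extends to $\beta=\infty$ by \eqref{zero}, and we let $m\downarrow0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
The claims about $v_\beta$ are contained in Lemma \ref{lem:exp}.

Suppose that $\xi$ is convex on $[-1,1]$. By \eqref{exp}, \eqref{low} and \eqref{guerra}, we have $|d_N|\leq CN^{-\lambda}$ on $[0,m_N]$. Since $1/2<\lambda<1$, for every fixed $x>0$,
$$
\log\e\exp\bigl(x\sqrt N(F_N(\beta)-P_\beta)\bigr)=\frac{v_\beta x^2}2+x\sqrt N\,d_N(x/\sqrt N)\longrightarrow\frac{v_\beta x^2}2.
$$
By Theorem \ref{thm1} and Gaussian concentration, the variables $\sqrt N(F_N(\beta)-P_\beta)$ have uniformly sub-Gaussian tails. Every subsequential limit therefore has an entire moment generating function, equal to $e^{v_\beta x^2/2}$ for $x>0$ and hence everywhere. This proves $(i)$.

For $(ii)$, let $\xi$ be arbitrary. As in \cite{AL}, we compare the derivative $f_N'(0)=\Var(NF_N(\beta))/(2N)$ with a chord. By convexity, \eqref{two} and \eqref{low},
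$$
\frac{\Var(NF_N(\beta))}N\leq\frac{2(f_N(m_N)-f_N(0))}{m_N}\leq v_\beta+CN^{-\lambda/2}.\qedhere
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model. arXiv:2609.09103, 2026.

\bibitem{AC17} A. Auffinger and W.-K. Chen. Parisi formula for the ground state energy in the mixed $p$-spin model. \emph{Ann. Probab.} 45 (2017), 4617--4631. arXiv:1606.05335.

\bibitem{BM} J. Boursier and J.-C. Mourrat. Free energy of non-convex multi-species Ising spin glasses with external fields. arXiv:2610.18350, 2026.

\bibitem{BL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{CGKLM} H.-B. Chen, A. Guionnet, J. Ko, B. Lacroix-A-Chez-Toine and J.-C. Mourrat. One-sided large deviations for the ground-state energy of spin glasses. arXiv:2603.06368, 2026.

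\bibitem{C} W.-K. Chen. A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. Preprint, 2023.

\bibitem{CDP} W.-K. Chen, P. Dey and D. Panchenko. Fluctuations of the free energy in the mixed $p$-spin models with external field. \emph{Probab. Theory Related Fields} 168 (2017), 41--53.

\bibitem{CHL} W.-K. Chen, M. Handschy and G. Lerman. On the energy landscape of the mixed even $p$-spin model. \emph{Probab. Theory Related Fields} 171 (2018), 53--95.

\bibitem{G} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233 (2003), 1--12.

\bibitem{JS} A. Jagannath and S. Sen. On the unbalanced cut problem and the generalized Sherrington-Kirkpatrick model. \emph{Ann. Inst. Henri Poincar\'e D} 8 (2021), 35--88.

\bibitem{L} P. Lopatto. Full replica symmetry breaking in the Sherrington-Kirkpatrick model. arXiv:2607.11756, 2026.

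\bibitem{OAI} OpenAI. The low-temperature Sherrington-Kirkpatrick free-energy limiting law. Preprint, github.com/openai/math, 2026.

\bibitem{P14} D. Panchenko. The Parisi formula for mixed $p$-spin models. \emph{Ann. Probab.} 42 (2014), 946--958.

\bibitem{T06} M. Talagrand. The Parisi formula. \emph{Ann. of Math.} 163 (2006), 221--263.

\bibitem{T07} M. Talagrand. Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis. \emph{J. Stat. Phys.} 126 (2007), 837--894.

\end{thebibliography}

\end{document}
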